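\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cp}{{\mathfrak p}}
\newcommand{\cP}{{\mathfrak P}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\Lie}{\mathop{\rm Lie}}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}

\begin{document}
\title{Zeros of Forms over Wildly Ramified $\cp$-adic Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $F_1,\ldots,F_r$ be forms of degrees $d_1,\ldots,d_r$ in $n$
variables, over a finite extension $K$ of $\Q_p$. Artin's conjecture
\cite[Preface]{Artin} predicts a non-trivial common zero in $K^n$
whenever
\begin{equation}\label{artin}
n>d_1^2+\ldots+d_r^2 .
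\end{equation}
No smaller number of variables would do, and Lang \cite{Lang} proved
the corresponding statement for $\F_q((t))$. The conjecture holds for
one quadratic form (Hasse \cite{Has}), for one cubic form (Lewis
\cite{Lew}) and for two quadratic forms (Demyanov \cite{Dem}). However
Terjanian \cite{Ter} found a quartic counterexample over $\Q_2$, and
one consisting of three cubic forms has appeared recently \cite{Cub}.
Indeed, by work of Arkhipov and Karatsuba \cite{ArK} and Alemu
\cite{Ale}, every $K$ has counterexamples in some degree. The problem
is therefore to fix the degrees, and to find the fields for which
Artin was right.

Ax and Kochen \cite{AK} showed that he was right once $p$ is large in
terms of the degrees. For a fixed prime $p$ the further results in the
literature require special degrees and a large residue field. Birch and
Lewis \cite{BL} treated one form of degree 5, and Laxton and Lewis
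\cite{LL} one form of degree 7 or 11, while Heath-Brown \cite{HB}
handled $r$ quadratic forms when the residue field has at least
$(2r)^r$ elements. All these arguments look for a non-singular zero of
the reduction of a minimal model. Such a zero need not exist, even for
three quadratic forms over $\Q_2$, see \cite{HBs}. In another direction
Kartas \cite{Kar} has obtained an Ax--Kochen theorem for certain
perfectoid fields, which have infinite degree over $\Q_p$.

In this paper we show that, for every prime $p$ and every choice of
degrees, the conjecture is true for almost all finite extensions of
$\Q_p$. What we use is wild ramification, and the residue field plays
no part. Let $v$ be the valuation with $v(p)=1$, and write $\delta(K)$
for the valuation of the different of $K/\Q_p$. Thus $p^{\delta(K)}$ is
the root discriminant of $K$.

\begin{theorem}\label{main}
Given $d_1,\ldots,d_r$ there is a positive integer $\Delta$ with the
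following property. If $p$ is any prime, and $K$ is a finite extension
of $\Q_p$ with $\delta(K)\ge\Delta$, then any forms of degrees
$d_1,\ldots,d_r$ over $K$ which satisfy {\rm (\ref{artin})} have a
non-trivial common zero over $K$.
\end{theorem}

In particular $4r+1$ variables suffice for $r$ quadratic forms over
such a field, and 17 variables suffice for a quartic form, even when
the residue field is $\F_2$. Fields of this kind are easy to write
down.

\begin{corollary}\label{c1}
The conclusion of Theorem \ref{main} holds for every algebraic
extension of $\Q_p$ which contains a primitive $p^{\Delta+1}$-th root
of unity, or a $p^{\Delta}$-th root of $p$.
\end{corollary}

Thus a single cyclotomic extension removes all the counterexamples of
the given degrees, over all $\cp$-adic fields of residue characteristic
$p$, and creates no new ones. Moreover the fields which the theorem
omits are rare.

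\begin{corollary}\label{c2}
Fix $p$ and $d_1,\ldots,d_r$. Among the extensions of $\Q_p$ of degree
at most $N$ in a fixed algebraic closure, the proportion for which
Artin's conjecture fails in these degrees tends to zero exponentially
as $N\to\infty$. The same is true among the totally ramified
extensions.
\end{corollary}

Theorem \ref{main} will be deduced from the following result of
Chevalley--Warning type for congruences. We write $\cO_K$ for the ring
of integers of $K$, and call a vector over $\cO_K$ primitive if one of
its coordinates is a unit.

\begin{theorem}\label{cong}
Let $F_1,\ldots,F_r\in\cO_K[x_1,\ldots,x_n]$ be forms of degree $d$,
and let $g$ and $k$ be positive integers such that
\[\delta(K)\ge k(dk+g+2)\quad\mbox{and}\quad n(k-5d)>dr(dk+g).\]
Then the forms have a primitive common zero modulo $p^g$.
\end{theorem}

If $n\ge(1+\varepsilon)d^2r$ one can choose $k$ in terms of $d$, $g$
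and $\varepsilon$ alone, so that Theorem \ref{cong} is both explicit
and uniform in $r$. Theorem \ref{main} is neither, since we pass from
congruences to equations by a compactness argument. We also stress that
our results say nothing about $\Q_p$ itself, or about its tamely
ramified extensions, for which $\delta(K)<1$.

To explain the method, recall that Chevalley's theorem rests on the
fact that a function on $\F_q^n$ which is supported at one point must
have large degree. Over $\F_q((t))$ one can apply this to the
coefficients of power series, but over $K$ the carries make the degrees
too large. We replace the degree by divisibility. The residue classes
modulo $p^m$ are regarded as the points of a finite flat group scheme,
on which a regular function with small support must be highly divisible
by $p$. We apply this to the usual character sum which detects the
solutions of a congruence. The characters will be regular functions if
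the congruence is multilinear, in a manner compatible with the
Hodge--Tate filtration of the group scheme. All this is carried out in
\S 2.

An arbitrary form does not have the required shape, and the main point
of the proof is to show that it nearly does. We divide the embeddings
of $K$ into $d$ classes, one for each argument of a multilinear form.
When $\delta(K)$ is large the embeddings are strongly clustered, and
the classes can be interlaced so finely that the corresponding
filtrations almost coincide modulo $p^m$. The multilinear congruence
can then be restricted to the diagonal at little cost. One factor $d$
in Artin's bound comes from the division into classes, and the other
from homogeneity. This argument occupies \S 3, and the remaining
deductions are made in \S 4. The results we quote on $p$-divisible
groups are stated as (A) and (B) in \S 2, and as (C) and (D) in \S 5.

\section{Geometric Considerations}

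Let $C$ be the completion of an algebraic closure of $\Q_p$, and let
$\cO$ be its ring of integers. We fix a compatible system of primitive
$p^m$-th roots of unity $\zeta_m\in C$, and use it to suppress Tate
twists. If $L'\subseteq L$ are free $\cO$-modules of the same finite
rank, we write $\lambda(L/L')$ for the valuation of the determinant of
the inclusion. This is additive in towers. In particular, if $L/L'$ has
a submodule isomorphic to $(\cO/p^k\cO)^s$ then $\lambda(L/L')\ge ks$.

We consider pairs $(T,W)$ in which $T$ is a free $\Z_p$-module of
finite rank and $W$ is a subspace of $T\otimes C$. We put
\[W(T)=W\cap(T\otimes\cO),\]
which is a free $\cO$-module of rank $\dim W$. A $p$-divisible group
$G$ over $\cO$ gives such a pair, with $T$ its Tate module and $W$ the
image of $\Lie G\otimes C$ under the Hodge--Tate embedding. We need the
following two facts.

\begin{enumerate}
\item[(A)] This construction is an equivalence between the category of
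$p$-divisible groups over $\cO$ and the category of all pairs $(T,W)$.
This is Theorem B of Scholze and Weinstein \cite{SW}.
\item[(B)] Under the Hodge--Tate embedding one has
$p^2W(T)\subseteq\Lie G\subseteq W(T)$. This is dual to the result of
Faltings and Fargues that the cokernel of the Hodge--Tate map
$T_p(G^{\vee})\otimes\cO\to\omega_G$ is killed by $p^{1/(p-1)}$ for odd
$p$, and by $4$ for $p=2$. See \cite[Chapitre II]{Far} and
\cite[\S 1]{PS}.
\end{enumerate}

Fix a pair $(T,W)$, with associated group $G$. We write $R_m$ for the
coordinate ring of the finite flat group scheme $G[p^m]$, whose
$\cO$-points form the group $T/p^mT$. The ring $R_m$ is free over $\cO$
and becomes \'etale over $C$. Hence its elements are determined by
their values, and we may view $R_m$ as a ring of $\cO$-valued functions
on $T/p^mT$.

We first describe some functions which belong to $R_m$. Let
$B=B_{\rm dR}^+$ be Fontaine's ring. This is a complete discrete
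valuation ring with residue field $C$, and it contains the algebraic
closure of $\Q_p$. Let $\xi$ be a uniformizer, and set
\begin{equation}\label{Xi}
\Xi=\{\xi^{-1}y:\, y\in T\otimes B,\;\; y\bmod\xi\in W\}.
\end{equation}
We say that a function $\Phi:T\to\Z_p$ is {\em admissible} if
$\Phi(x)=M(x,\ldots,x)$ for a multilinear form $M:T^d\to\Z_p$ which,
after extension of scalars, satisfies
\begin{equation}\label{adm}
M(\Xi,\ldots,\Xi)\subseteq\xi^{-1}B.
\end{equation}
Thus we ask for a simple pole where one would expect a pole of order
$d$. The proof of the next lemma is postponed to \S 5.

\begin{lemma}\label{app}
If $\Phi$ is admissible then the function $x\mapsto\zeta_m^{\Phi(x)}$
belongs to $R_m$, for every $m\ge 1$.
\end{lemma}

We turn to the principle which replaces Chevalley's theorem. It is a
variant of Tate's formula for the different of a complete intersection
\cite[Appendix]{MR}.

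\begin{lemma}\label{supp}
Let $T_1$ be a lattice with $p^mT\subseteq T_1\subseteq T$, and suppose
that $f\in R_m$ vanishes at every point outside $T_1/p^mT$. Then
\[v(f(0))\ge\lambda(W(T)/W(T_1))-2\dim W.\]
\end{lemma}

We may assume that $w=\dim W$ is positive. By (A) the pair $(T_1,W)$
comes from a $p$-divisible group $G_1$. Multiplication by $p^m$ from
$T$ to $T_1$, and the inclusion of $T_1$ in $T$, produce isogenies
\[\phi:G\to G_1,\qquad \psi:G_1\to G\]
with $\psi\phi=p^m$. The points of the kernel of $\phi$ are those of
$T_1/p^mT$.

Choose coordinates $X_1,\ldots,X_w$ and $Y_1,\ldots,Y_w$ on the formal
groups of $G$ and $G_1$, and put $P=\cO[[X_1,\ldots,X_w]]$. Our
isogenies are given by power series $\phi_i(X)$ and
$\psi_i(Y)=\sum_j\psi_{ij}(Y)Y_j$, without constant terms.
Multiplication by $p^m$ is then given by
\[\chi_i=\sum_{j=1}^w\psi_{ij}(\phi)\,\phi_j\qquad(1\le i\le w),\]
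and the identity component of $G[p^m]$ has coordinate ring $P/(\chi)$.
We represent the restriction of $f$ to this component by a power
series, which we also call $f$. For each $j$ the product $f\phi_j$
vanishes at every point of the component, and hence lies in $(\chi)$.
Thus $f$ belongs to the ideal quotient $(\chi):(\phi)$.

Isogenies are finite and flat, so that both $\phi_1,\ldots,\phi_w$ and
$\chi_1,\ldots,\chi_w$ are regular sequences in $P$. We therefore have
the standard formula
\[(\chi):(\phi)=(\chi)+(J),\qquad J=\det(\psi_{ij}(\phi)).\]
(This needs no Noetherian hypothesis. The functors
${\rm Hom}(-,P/(\chi))$ and ${\rm Ext}_P^w(-,P)$ agree on
$P/(\chi)$-modules, and the Koszul complexes show that the latter takes
the surjection $P/(\chi)\to P/(\phi)$ to multiplication by $J$.)
Setting $X=0$ we find that $v(f(0))\ge v(J(0))$. However $J(0)$ is the
determinant of the map induced by $\psi$ on Lie algebras, which is just
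an inclusion of lattices in $W$. It now follows from (B) that
\begin{eqnarray*}
v(J(0))&=&\lambda(W(T)/\Lie G_1)-\lambda(W(T)/\Lie G)\\
&\ge&\lambda(W(T)/W(T_1))-2w,
\end{eqnarray*}
and Lemma \ref{supp} is proved.
\bigskip

Now let $\Phi_1,\ldots,\Phi_s$ be admissible. By Lemma \ref{app} the
function
\[f(x)=\prod_{i=1}^s\;\sum_{u=0}^{p^m-1}\zeta_m^{u\Phi_i(x)}\]
lies in $R_m$. It has $f(0)=p^{ms}$, and it vanishes unless $p^m$
divides each $\Phi_i(x)$. On applying Lemma \ref{supp} we reach the
main result of this section.

\begin{lemma}\label{fund}
Let $\Phi_1,\ldots,\Phi_s$ be admissible for the pair $(T,W)$, and let
$T_1$ be a lattice with $p^mT\subseteq T_1\subseteq T$. Suppose that
every solution $x\in T$ of the congruences
\[\Phi_1(x)\equiv\ldots\equiv\Phi_s(x)\equiv 0\pmod{p^m}\]
belongs to $T_1$. Then
\[\lambda(W(T)/W(T_1))\le ms+2\dim W.\]
\end{lemma}

\section{Zeros of Congruences}

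We regard $K$ as a subfield of $C$, and write $N=[K:\Q_p]$. Choose
$\alpha$ so that $\cO_K=\Z_p[\alpha]$, and let $S\subset\cO$ be the set
of its $N$ conjugates. Then
\begin{equation}\label{diff}
\delta(K)=\sum_{z\in S,\;z\not=\alpha}v(\alpha-z).
\end{equation}
We begin with the well-known fact that no single term here is large.

\begin{lemma}\label{sep}
We have $v(\alpha-z)\le 2$ for every $z\in S$ other than $\alpha$.
\end{lemma}

Suppose to the contrary that $v(\sigma\alpha-\alpha)>2$ for an
embedding $\sigma$ other than the identity. Then $v(\sigma x-x)>2$ for
all $x\in\cO_K$. In particular $\sigma$ fixes the roots of unity of
order prime to $p$, and hence the maximal unramified subfield of $K$.
Let $\pi$ be a uniformizer, with Eisenstein equation
$\sum_{i=0}^e c_i\pi^i=0$ over this subfield, and put
$u=\sigma\pi/\pi$. Then $u\not=1$ and $v(u-1)>1$, whence
$v(u^i-1)=v(i)+v(u-1)$ for $i\ge 1$. Now
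\[\sum_{i=1}^e c_i\pi^i(u^i-1)=0.\]
The last term is non-zero, and each non-zero term has valuation
congruent to $i/e+v(u-1)$ modulo $\Z$. These valuations are distinct,
and we have a contradiction.
\bigskip

It follows that if $\delta(K)$ is large the conjugates must gather in
large clusters. The next lemma exploits this, and is the only place in
which our hypothesis on $\delta(K)$ is used.

\begin{lemma}\label{runge}
Let $d$, $k$ and $m$ be positive integers, and suppose that
$\delta(K)\ge k(m+2)$. Then there are disjoint subsets
$S_1,\ldots,S_d$ of $S$, and polynomials $h,h_1,\ldots,h_d\in\cO[t]$,
such that
\begin{enumerate}
\item[(i)] $h$ is monic, of degree at most $N(1-1/d+3/k)$;
\item[(ii)] $h_j$ vanishes on $S\setminus S_j$, for each $j$;
\item[(iii)] $h_j\equiv h\pmod{p^m\cO[t]}$, for each $j$.
\end{enumerate}
\end{lemma}

By Lemma \ref{sep} the sum (\ref{diff}) has more than $k$ terms. Let
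$\rho\ge 0$ be the $k$-th largest of them. The relation
$v(z-z')\ge\rho$ divides $S$ into equivalence classes, which we call
clusters. The Galois group permutes these transitively, so that they
have a common size $c$, and $c>k$. Choose a point $z_D$ in each cluster
$D$. For $z\in S$ the quantity
\[v_D(z)=\min\{\rho,\,v(z_D-z)\}\ge 0\]
depends only on $D$ and on the cluster containing $z$. Moreover
\[\gamma=\sum_{D'}v_D(z_{D'})=\frac1c\sum_{z\in S}v_D(z)\]
is independent of $D$, by transitivity. On taking $D$ to be the cluster
of $\alpha$, and discarding the $k$ largest terms of (\ref{diff}), we
see that
\begin{equation}\label{gam}
c\gamma\ge\delta(K)-2k\ge km.
\end{equation}

We choose the disjoint sets $S_j$ so that each contains exactly $[c/d]$
points from every cluster. Thus $S\setminus S_j$ contains $b=c-[c/d]$
points from every cluster. We put $b'=\lceil c/k\rceil$ and define
\[h(t)=\prod_D(t-z_D)^{b+b'}.\]
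Since
\[\deg h=\frac{N}{c}(b+b')\le N\left(1-\frac1d+\frac1k+\frac2c\right)\]
we have (i).

Now fix $j$, and list the points of $S\setminus S_j$ as
$z_1,z_2,\ldots$\,. Newton's formula for the polynomial which
interpolates $h$ at these points is
\[h_j^*(t)=\sum_l a_l\prod_{i<l}(t-z_i),\]
where the divided difference $a_l$ is the sum of the residues of
\[\omega=\frac{h(t)\,dt}{(t-z_1)\ldots(t-z_l)}\]
at $z_1,\ldots,z_l$. We claim that $v(a_l)\ge m$ for every $l$. Once
this is known, the polynomial $h_j=h-h_j^*$ will satisfy (ii) and
(iii).

It is enough to bound the contribution to $a_l$ from a single cluster
$D$. We substitute $t=z_D+\tau u$, where $v(\tau)=\rho$. If $z\in D$
then $t-z=\tau(u-\beta)$ for some $\beta\in\cO$, while if
$z\in S\setminus D$ then $t-z=(z_D-z)(1-\beta u)$ with $v(\beta)>0$. In
either case the constant factor has valuation $v_D(z)$. In every
cluster the numerator of $\omega$ has at least $b'$ more linear factors
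than the denominator. It follows that
\[\omega=\kappa\,\frac{U(u)\,du}{V(u)V_1(u)},\qquad
v(\kappa)\ge b'\gamma,\]
where $U\in\cO[u]$, the polynomial $V$ is monic with roots in $\cO$,
and $V_1$ is a product of factors $1-\beta u$ with $v(\beta)>0$. The
contribution from $D$ is the sum of the residues at the roots of $V$,
and is zero if $V=1$. Otherwise we note that $V_1$ is a unit in
$\cO[u]/(V)$, so that $U/V_1$ is represented modulo $V$ by a polynomial
over $\cO$ of degree less than $\deg V$. The sum in question is
$\kappa$ times the coefficient of $u^{\deg V-1}$ in this polynomial.
Its valuation is therefore at least $b'\gamma$, and $b'\gamma\ge m$ by
(\ref{gam}). This proves the claim, and with it Lemma \ref{runge}.
\bigskip

We can now prove Theorem \ref{cong}. Put $m=dk+g$, so that Lemma
\ref{runge} applies, and suppose that the forms have no primitive
common zero modulo $p^g$. Any non-zero $\x\in\cO_K^n$ can be written as
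$a\y$ with $\y$ primitive, and then $v(F_i(\x))<dv(a)+g$ for some $i$.
Consequently
\begin{equation}\label{aniso}
F_1(\x)\equiv\ldots\equiv F_r(\x)\equiv 0\pmod{p^m}
\quad\Longrightarrow\quad\x\in p^k\cO_K^n.
\end{equation}

We shall apply Lemma \ref{fund} to the $\Z_p$-modules
\[T=\{(\x_1,\ldots,\x_d)\in(\cO_K^n)^d:\,
\x_1\equiv\ldots\equiv\x_d\pmod{p^m}\}\]
and
\[T_1=\{(\x_1,\ldots,\x_d)\in T:\,\x_1\in p^k\cO_K^n\}.\]
Clearly $p^mT\subseteq T_1$. The embeddings of $K$ are indexed by $S$,
and they identify $K\otimes_{\Q_p}C$ with $C^S$, and
$K\otimes_{\Q_p}B$ with $B^S$. An element of $T\otimes C$ is therefore
a $d$-tuple of functions $\x_j:S\to C^n$. We let $W$ consist of those
tuples in which each $\x_j$ is supported on $S_j$, so that
\begin{equation}\label{dimW}
\dim W\le nN.
\end{equation}
The module (\ref{Xi}) then consists of the tuples in which $\x_j$ takes
values in $\xi^{-1}B^n$ on $S_j$, and in $B^n$ elsewhere.

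By treating each monomial separately we can find $\cO_K$-multilinear
forms $M_i:(\cO_K^n)^d\to\cO_K$, not necessarily symmetric, for which
$M_i(\x,\ldots,\x)=F_i(\x)$. Consider the function
$M_i(\x_1,\ldots,\x_d)$ on $T$. It is the restriction to the diagonal
of the $\Z_p$-multilinear map $T^d\to\cO_K$ which takes the $j$-th
component of its $j$-th argument, for each $j$, and applies $M_i$.
After extension of scalars this map is computed separately at each
$z\in S$, using the corresponding conjugate of $M_i$. Since $z$ lies in
at most one of the sets $S_j$, the map sends $\Xi^d$ into
$\xi^{-1}(K\otimes B)$. Hence the $N$ coordinates of
$M_i(\x_1,\ldots,\x_d)$ with respect to a $\Z_p$-basis of $\cO_K$ are
admissible. This gives us $rN$ admissible functions in all. On $T$ we
have
\[M_i(\x_1,\ldots,\x_d)\equiv F_i(\x_1)\pmod{p^m},\]
so that their common zeros modulo $p^m$ lie in $T_1$, by
(\ref{aniso}). Lemma \ref{fund} and (\ref{dimW}) now show that
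\begin{equation}\label{upper}
\lambda(W(T)/W(T_1))\le mrN+2nN.
\end{equation}

For a lower bound we put
\[A=\cO_K\otimes_{\Z_p}\cO=\cO[t]\Big/\Big(\prod_{z\in S}(t-z)\Big).\]
Since $\cO$ is flat over $\Z_p$, the modules $T\otimes\cO$ and
$T_1\otimes\cO$ are defined inside $(A^n)^d$ by the same congruences as
before. Thus the first component gives an embedding
\[W(T)/W(T_1)\hookrightarrow(A/p^kA)^n.\]
For any $\y\in A^n$, parts (ii) and (iii) of Lemma \ref{runge} show
that $(h_1\y,\ldots,h_d\y)$ belongs to $W(T)$, and its image is
$h\y\bmod p^k$. Let $\ell=N-\deg h$. Our hypotheses imply that $k>5d$,
whence $\ell\ge N(1/d-3/k)>0$. Since $h$ is monic, the elements
$h,th,\ldots,t^{\ell-1}h$ form part of an $\cO$-basis of $A$. The image
therefore contains a copy of $(\cO/p^k\cO)^{n\ell}$, and
\[\lambda(W(T)/W(T_1))\ge kn\ell\ge nN(k/d-3).\]
On comparing this with (\ref{upper}) we obtain
$n(k-5d)\le dr(dk+g)$. This contradicts our hypothesis, and Theorem
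\ref{cong} follows.

\section{Completion of the Proofs}

An individual system without zeros may have primitive zeros modulo an
arbitrarily high power of $p$. Nonetheless a bounded power is enough if
we consider all systems at once.

\begin{lemma}\label{lift}
Given $n$, $r$ and $d$ there is a positive integer $g$ with the
following property, for all $p$ and all finite extensions $K$ of
$\Q_p$. If every system of $r$ forms of degree $d$ in $n$ variables
over $\cO_K$ has a primitive zero modulo $p^g$, then every such system
has a non-trivial zero over $K$.
\end{lemma}

We use the familiar device of coarsening a valuation until the residue
characteristic is zero, which is also at work in \cite{Kar}. We may
then apply the theorem of Ax--Kochen \cite{AK} and Ershov \cite{Ers}.
This states that two Henselian valued fields of residue characteristic
zero are elementarily equivalent, provided that their residue fields
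are elementarily equivalent, and likewise their value groups.

Recall that a $\Z$-group is an ordered abelian group $\Gamma$ with a
least positive element $1$, such that $\Gamma/\Z$ is divisible. Call a
pair $(V,\varpi)$ {\em suitable} if $V$ is a Henselian valuation ring
whose value group $\Gamma$ is a $\Z$-group, and $\varpi$ is a non-zero
non-unit of $V$ such that $j$ divides $\varpi^j$ for every positive
integer $j$. The pairs $(\cO_K,p)$ are suitable, as are ultraproducts
of suitable pairs. For a suitable pair we define
\[\cP=\bigcap_{g\ge 1}\varpi^gV,\qquad V^{\circ}=V/\cP.\]
The ideal $\cP$ is prime, and corresponds to the convex subgroup $H$ of
$\Gamma$ generated by the value of $\varpi$. Since $H$ is a $\Z$-group
the pair $(V^{\circ},\varpi)$ is again suitable, and in particular
$V^{\circ}$ has characteristic zero. The localization $V_{\cP}$ is a
Henselian valuation ring with the same field of fractions as $V$. Its
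residue field is the field of fractions of $V^{\circ}$, and its value
group $\Gamma/H$ is divisible.

All our ultraproducts will be taken with respect to one non-principal
ultrafilter on $\N$. If $(V,\varpi)$ is such an ultraproduct it is
$\aleph_1$-saturated, whence
\begin{equation}\label{sat}
\cP\not=0\quad\mbox{and}\quad V^{\circ}=\varprojlim_g V/\varpi^gV.
\end{equation}

Suppose now that the lemma fails for every $g$, and let $K_g$ be a
counterexample, of residue characteristic $p_g$. Let $(V_1,\varpi)$ be
the ultraproduct of the pairs $(\cO_{K_g},p_g)$, put
$V_2=V_1^{\circ}$, and let $L_1$ and $L_2$ be the fields of fractions.
Write $\mathcal{A}$ for the first-order sentence which asserts that any
$r$ forms of degree $d$ in $n$ variables have a non-trivial common
zero. It is false in each $K_g$, and hence false in $L_1$.

On the other hand $\mathcal{A}$ is true in $L_2$. Indeed a system over
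$L_2$ may be scaled to have coefficients in $V_2$, and then lifted to
$V_1$. The lift is represented by a sequence of systems, the $g$-th of
which is defined over $\cO_{K_g}$ and has a primitive zero modulo
$p_g^g$. These zeros define a vector over $V_1$, with a unit
coordinate, at which the forms take values in $\cP$. Its image over
$V_2$ is the required zero.

To reach a contradiction we show that $L_1$ and $L_2$ are elementarily
equivalent. We may replace them by their ultrapowers, which are the
fields of fractions of the ultrapowers $V_1^*$ and $V_2^*$. We have
$V_1/\varpi^gV_1=V_2/\varpi^gV_2$ for every $g$, and so the same holds
for $V_1^*$ and $V_2^*$. It follows from (\ref{sat}) that
$(V_1^*)^{\circ}\cong(V_2^*)^{\circ}$. Thus the localizations of
$V_1^*$ and $V_2^*$ described above have isomorphic residue fields, of
characteristic zero. Their value groups are divisible, and are
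non-trivial by (\ref{sat}). Any two such ordered groups are
elementarily equivalent, and the Ax--Kochen--Ershov theorem completes
the proof of Lemma \ref{lift}.
\bigskip

We proceed to Theorem \ref{main}. Suppose first that all the degrees
are equal to $d$. By setting superfluous variables to zero we may take
$n=d^2r+1$. Let $g$ be as in Lemma \ref{lift}, and put
\[k=5dn+drg+1,\qquad \Delta=k(dk+g+2).\]
Then $n(k-5d)-dr(dk+g)=1$, and the result follows from Theorem
\ref{cong}.

Unequal degrees are handled by Lang's device \cite{Lang}. For each $j$
the reduced norm of a division algebra provides a form $H_j$ over $K$,
of degree $j$ in $j^2$ variables, with only the trivial zero. Put
$d=d_1\ldots d_r$, and take $d^2$ vectors $\x_l$, each of $n$
variables. For each $i$ we arrange the $d^2$ values $F_i(\x_l)$ into
$d_i^2$ blocks of size $(d/d_i)^2$, and apply $H_{d/d_i}$ to every
block. This produces $r'=\sum d_i^2$ forms of degree $d$, in
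$d^2n>d^2r'$ variables. By the case just treated they have a
non-trivial common zero once $\delta(K)$ is large enough in terms of
$d$ and $r'$. Any non-zero $\x_l$ occurring in it is a common zero of
the $F_i$. This proves Theorem \ref{main}.

For Corollary \ref{c1} we have only to note that
\[\delta(\Q_p(\zeta_s))=s-\frac{1}{p-1},\qquad
\delta(\Q_p(p^{1/p^s}))=s+1-p^{-s},\]
that $\delta$ does not decrease in an extension, and that the
coefficients of any given system generate a field of finite degree.

For Corollary \ref{c2} we use Krasner's enumeration \cite{Kra} of
$\cp$-adic fields, see also \cite{PR}. Consider the extensions with
ramification index $e$ and residue field of size $q=p^f$, for which
\[e\delta(K)=e-1+ae+b,\qquad a\ge 0,\quad 0\le b<e.\]
Put $\sigma_a=p^{-1}+\ldots+p^{-a}$. When $b=0$ there are
$eq^{e\sigma_a}$ such fields if $a=v(e)$, and none otherwise. When
$b>0$ there are
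\[e(q-1)q^{e\sigma_a+[(b-1)/p^{a+1}]}\]
if $v(b)\le a<v(e)$, and none otherwise. In every case the number is at
most $ep^{ef\sigma_{a+1}}$. If $\delta(K)<\Delta$ then $a+1\le\Delta$.
On summing over $e,f,a$ and $b$ we find that at most
\[\Delta N^4p^{N\sigma_{\Delta}}\]
fields of degree up to $N$ can violate Artin's conjecture in the given
degrees. Now take $e$ to be the largest multiple of $p^{\Delta+1}$ not
exceeding $N$, with $f=1$, $a=v(e)$ and $b=0$. This shows that the
number of totally ramified extensions of degree up to $N$ is
$\gg_{p,\Delta}p^{N\sigma_{\Delta+1}}$. Since
$\sigma_{\Delta+1}>\sigma_{\Delta}$, both parts of the corollary
follow.

\section{Multilinear Forms on $p$-Divisible Groups}

It remains to prove Lemma \ref{app}. For $d=2$ it is a consequence of
(A) and Cartier duality. For larger $d$ the model is the determinant
pairing on a Lubin--Tate group, for which see Hedayatzadeh \cite{Hed}
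and \cite[\S 6.4]{SW}. We shall obtain the general case from
Dieudonn\'e theory, using the following results.

\begin{enumerate}
\item[(C)] Finite free Breuil--Kisin--Fargues modules over Fontaine's
ring $A_{\rm inf}$ form a category equivalent to that of pairs
$(T,\Xi)$, in which $T$ is a free $\Z_p$-module of finite rank and
$\Xi$ is a $B$-lattice in $T\otimes B[\xi^{-1}]$. The equivalence
respects tensor products, and takes $A_{\rm inf}$ to $(\Z_p,B)$. This
is a theorem of Fargues, see \cite[Theorem 4.28]{BMS1} and
\cite[Theorem 14.1.1]{Berk}.
\item[(D)] Let $R$ be a quasiregular semiperfectoid ring, and write
$\Pi_R$ for its associated prism. There is a fully faithful
contravariant functor $\M$ from $p$-divisible groups over $R$ to finite
projective $\Pi_R$-modules with a semilinear Frobenius map. It commutes
with base change, and $\M(\Q_p/\Z_p)=\Pi_R$. For $R=\cO$ we have
$\Pi_R=A_{\rm inf}$, and the dual of $\M(G)$ is a
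Breuil--Kisin--Fargues module. It corresponds under (C), functorially
in $G$, to the Tate module $T$ with the lattice (\ref{Xi}). These
results are due to Ansch\"utz and Le Bras \cite[Theorem 4.74 and
\S 4.3]{ALB}, together with \cite[Theorem 14.4.1]{Berk}.
\end{enumerate}

Let $\Phi$ be admissible, with multilinear form $M$. The group
$\mu_{p^\infty}$ corresponds to the pair $(\Z_p,\xi^{-1}B)$. Thus the
condition (\ref{adm}) says precisely that $M$ is a morphism from
$(T,\Xi)^{\otimes d}$ to this pair. On applying (C) and dualizing we
obtain a map
\[M^*:\M(\mu_{p^\infty})\to\M(G)^{\otimes d}\]
which commutes with Frobenius.

Let $R$ be any quasiregular semiperfectoid $\cO$-algebra, and let
$x:\Q_p/\Z_p\to G$ be a homomorphism over $R$. We may form the
composite
\[\M(\mu_{p^\infty,R})\xrightarrow{\;M^*\;}\M(G_R)^{\otimes d}
\xrightarrow{\;\M(x)^{\otimes d}\;}\Pi_R.\]
By (D) this comes from a unique homomorphism
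$\Q_p/\Z_p\to\mu_{p^\infty}$ over $R$, that is to say, from a
compatible system of $p^m$-th roots of unity $\eta_m(x)\in R$. The
construction commutes with base change. If $R=\cO$ then $x$ is an
element of $T$, and under (C) the dual of our composite is the map
$\Z_p\to T^{\otimes d}\to\Z_p$ which sends $1$ to $M(x,\ldots,x)$.
Hence
\begin{equation}\label{val}
\eta_m(x)=\zeta_m^{\Phi(x)}\qquad(x\in T).
\end{equation}

We now apply the construction to the universal $x$. Multiplication by
$p$ from $G[p^{j+1}]$ to $G[p^j]$ gives faithfully flat inclusions
$R_j\subseteq R_{j+1}$. We let $R$ be the $p$-adic completion of
$\bigcup_jR_j$. Faithful flatness shows that
\begin{equation}\label{ff}
R_j\cap p^sR=p^sR_j
\end{equation}
for all $j$ and $s$. Each $R_j$ is a finite flat local complete
intersection over $\cO$, so that $R$ is quasisyntomic. Modulo $p$,
multiplication by $p$ on $G$ factors through the relative Frobenius
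map, and every element of $\cO/p\cO$ is a $p$-th power. Hence every
element of $R/pR$ is a $p$-th power. Since $R$ is an algebra over the
perfectoid ring $\cO$, it is therefore quasiregular semiperfectoid, see
\cite[Definition 4.20]{BMS2}.

The maps $R_j\to R$ define a homomorphism $x_0:\Q_p/\Z_p\to G$ over
$R$, and every $x\in T$ arises from $x_0$ by an evaluation map
$R\to\cO$. In view of (\ref{val}), the element $\eta=\eta_m(x_0)$ of
$R$ takes the value $\zeta_m^{\Phi(x)}$ at each $x\in T$.

Finally we descend from $R$ to $R_m$. Choose $j\ge m$ and $a\in R_j$
with $a\equiv\eta\pmod{p^{m+2}R}$. Since $\eta^{p^m}=1$ it follows from
(\ref{ff}) that $a^{p^m}\in 1+p^{m+2}R_j$. The element
\[a'=a\exp\big(-p^{-m}\log(a^{p^m})\big)\]
is therefore defined in $R_j$. It is a $p^m$-th root of unity, and is
congruent to $\eta$ modulo $p^2$. Distinct roots of unity in $\cO$ are
incongruent modulo $p^2$, whence $a'(x)=\zeta_m^{\Phi(x)}$ for every
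$x\in T$. This function depends only on $x$ modulo $p^mT$. Since
$R_m[1/p]$ contains all $C$-valued functions on $T/p^mT$ we have
$p^sa'\in R_m$ for some $s$, and (\ref{ff}) then shows that
$a'\in R_m$. Lemma \ref{app} is now established.

\end{document}
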